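\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\sect}[1]{\bigskip\bigskip\noindent{\bf #1}\par\medskip}
\newcommand{\sub}[1]{\bigskip{\bf #1}\par\medskip}
\newcommand{\st}[2]{\medskip\noindent{\bf #1} {\it #2}\par}
\newcommand{\pf}{\medskip\noindent{\bf Proof.} }
\newcommand{\g}{\mathfrak g}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cW}{{\cal W}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\bA}{{\bf A}}
\newcommand{\bP}{{\bf P}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\rto}{\dashrightarrow}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\bf Hasse principle for exceptional groups over function fields of}
\smallskip
\centerline{\bf surfaces and groups with the same maximal tori}
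\bigskip\bigskip

\centerline{\bf Introduction}
\bigskip

Bayer--Fluckiger, Lee and Parimala [BLP 14], following Prasad and Rapinchuk [PR 10], decide which tori embed in a classical group over a global field, and study how far the group is determined by its maximal tori. Results of this kind rest on the Hasse principle for simply connected groups. Over a finitely generated field, Chernousov, Rapinchuk and Rapinchuk conjecture that only finitely many groups have the same maximal tori as a given one, and that only finitely many have good reduction on a given model (cf. [RR 20], Conjectures 8.10 and 5.7).

\medskip
The first open case is that of two--dimensional global fields. There, finiteness for good reduction is known for several families of classical groups, for type $G_2$, and for the groups of type $F_4$ split by a quadratic extension ([CRR 19], [CRR 24], [R 26]); Hasse principles for classical groups are proved in [PP 03]. These works classify the groups by cohomological invariants. Types $E_6$, $E_7$ and $E_8$ are left open in [R 26], even for groups split by a quadratic extension.

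\medskip
Let $K$ be the function field of a surface over a finite field of characteristic $p>7$, and let $G$ be a split simply connected group of exceptional type. We prove the following two--dimensional analogue of Harder's theorem (cf. Theorem 7.1.2.).

\medskip
{\it Two $G$--torsors over $K$ that are isomorphic over the completions of $K$ at all divisorial valuations become isomorphic over a constant extension of $p$--power degree. If $G$ is not of type $E_8$, then they are isomorphic over $K$.}

\medskip
Neither torsor is assumed to be trivial or isotropic. As an application, both conjectures hold over $K$ for all groups of type $F_4$, and within the class of inner forms of type $E_6$ or $E_7$ with trivial Tits algebras (cf. 7.2.). In type $E_8$ we fall short of this: we obtain finiteness only over the constant ${\bf Z}_p$--extension of $K$. The extension could be removed if groups of $R$--equivalence classes were known to be abelian, or merely locally finite. Groups with non--trivial Tits algebras and curves over number fields are not treated.

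\medskip
The proof uses no cohomological invariants. We write $K=F(X)$, with $X$ a curve over a global field $F$. In \S 2 we introduce $F$--varieties parametrizing the isomorphisms with simple poles between two torsors on $X$, and in \S 3 we show that they carry many rational curves. In \S 4 we prove a local--global principle for such varieties over an infinite field of constants. The constant extension is removed in \S 5, and \S 6 deals with the local conditions.

\medskip
The idea of studying rational curves on spaces of sections is due to de Jong, He and Starr [JHS 11], whose theorem over algebraically closed constants is one of our inputs. We use the smoothing of combs of [Ko 96] and [GHS 03], and a form of Harari's formal lemma [Hr 94]. Galois invariant families of curves are used to construct zero--cycles in [KT 25] and [TX 26]; here we need rational points, and we have no smooth projective model.

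\sect{\S 1. Definitions, notation and basic facts}

\sub{1.1. Groups and torsors}

All fields have characteristic $p>7$. We denote by $G$ a split simply connected ${\bf F}_p$--group of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$, by $\g$ its Lie algebra and by $W$ its Weyl group. The order of $W$ is prime to $p$. A {\it strongly inner form} of $G$ is the automorphism group of a $G$--torsor.

The set $H^1(K,G)$ is trivial if $K$ is a global function field [Ha 75], a complete discretely valued field with perfect residue field of dimension $\le 1$ [BT 87], or the function field of a surface over an algebraically closed field ([JHS 11], Theorem 1.4).

\sub{1.2. Long root vectors}

Let $\theta$ be the highest root, and let $\g=\g_{-2}\oplus\dots\oplus\g_2$ be the grading defined by $\theta^\vee$. A {\it long root vector} is a conjugate $v$ of an element of $\g_2$; we write $\exp(v)$ for the corresponding root element. The lines spanned by these vectors are called {\it flags}. They form a projective homogeneous variety $\cF$, with tautological line bundle $L$. The following facts are standard.

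\smallskip
(a) The long root vectors span $\g$, and those lying in $\g_1$ span $\g_1$. Every root is conjugate to a root of $\g_1$. The cone of long root vectors has tangent space $[v,\g]$ at $v$.

\smallskip
(b) The group $\Pic(\cF)$ is generated by $L$, and $H^0(\cF,L^{-1})=\g^*$.

\smallskip
(c) The orbit of the flag $\g_2$ under the group ${\rm SL}_2$ attached to $\theta$ is a smooth rational curve on which $L$ has degree $-2$. Its normal bundle has fibre $\g_{-1}$, hence is a sum of copies of $\cO(1)$. We call its translates {\it conics}. The tangent lines to the conics through a point span the tangent space.

\medskip
Let $\Delta_i$ be the principal minors, that is, the highest weight coefficients of the fundamental representations. The big cell $G^\circ$ is the locus where none of them vanishes. The locus where only $\Delta_i$ vanishes is the Bruhat cell $B^-s_iB$; it is isomorphic to an open subset of an affine space.

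\st{Lemma 1.2.1.}{There are long root vectors $v_1,\dots,v_N$ such that the morphism $\pi:\bA^N\to G$ given by $\pi(f)=\prod_j\exp(f_jv_j)$ has a section $s$ over $G^\circ$.}

\pf An element of $G^\circ$ is a product, in a fixed order, of root elements whose coefficients are regular functions on $G^\circ$; for the torus part, use $\alpha^\vee(a)=w_\alpha(a)w_\alpha(-1)$. By (a), a short root element is conjugate into the Heisenberg group with Lie algebra $\g_1\oplus\g_2$, where it is a product of long root elements with polynomial coefficients.

\sub{1.3. $R$--equivalence}

If $G'$ is a reductive group over an infinite field $K$, let $N(G')\subset G'(K)$ be generated by the images of the $K$--points of quasi--trivial tori under homomorphisms to $G'$. This subgroup is normal and Zariski dense, and its elements are $R$--trivial.

\st{Lemma 1.3.1.}{Let $G'$ be a strongly inner form of $G$. Then the exponent of $G'(K)/N(G')$ divides $30$. It divides $6$ if $G$ is not of type $E_8$.}

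\pf Every coset meets a maximal torus $T$, and the Galois group acts on the characters of $T$ through $W$. Take a $W$--orbit of pairs of characters $\pm\chi$, and an equivariant family of cocharacters $\lambda_\chi=-\lambda_{-\chi}$. The endomorphism $x\mapsto\prod_{\pm\chi}\lambda_\chi(\chi(x))$ of $T$ factors through a Weil restriction of tori of rank one. By Hilbert's Theorem 90, it sends $T(K)$ into $N(G')$. It commutes with $W$, so it is a power map, and the exponent is found by taking the trace.

The long roots and their coroots give the exponents $3,6,12,18,30$ in types $G_2,F_4,E_6,E_7,E_8$. The minuscule weights give $18$ in type $E_6$, with $\lambda_\chi=3\chi$, and $12$ in type $E_7$, with $\lambda_\chi=2\chi$.

\sect{\S 2. Isomorphisms with simple poles}

In this section and the next one, $F$ is an infinite field, $X$ is a smooth projective geometrically connected $F$--curve of genus $g_X$ with canonical bundle $\omega$, and $E,E'$ are $G$--torsors on $X$. Set $Y={\rm Isom}(E,E')$. This is a right torsor under $\cG={\rm Aut}(E)$. Let $\g_E$ and $\cF_E\to X$ be the twists of $\g$ and $\cF$. A local section $\ell$ of $\cF_E$ defines a line subbundle $L_\ell\subset\g_E$.

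\sub{2.1. The varieties $Z_{\cL}$}

Let $x$ be a geometric point of $X$, with local parameter $t$. A {\it simple pole} at $x$ is a pair consisting of a flag $\ell(x)$ and a coset $\cG(\widehat\cO_x)\exp(c)$, where $\ell$ is a formal section of $\cF_E$ and $c\in L_\ell(x)$. The simple poles form a $\bP^1$--bundle $H\to\cF_E$, the relative form of the usual resolution of the quasi--minuscule Schubert variety (cf. [NP 01]).

The poles with trivial coset form a section of $H\to\cF_E$, and we call them {\it trivial}. The others are determined by their cosets, which fill the double coset of $\theta^\vee(t)$. The right action of $\cG(\widehat\cO_x)$ on $H_x$ factors through $\cG(\cO_x/t^2)$. For fixed $\ell$, the residues $c\in L_\ell(x)/L_\ell$ fill an affine line in the fibre over $\ell(x)$. A given simple pole with this flag lies on the line if the $1$--jet of $\ell$ is general.

\medskip
For $\cL\in\Pic(X)$, let $Z_\cL$ be the $F$--scheme of triples $z=(D,h,y)$, where $D\in|\cL|$ is an \'etale divisor, $h$ is a section of $H$ over $D$, and $y$ is a section of $Y$ over $X-D$ which near $D$ is the product of a regular section and an element of the coset $h$. In other words, $Z_\cL$ is the fibre over $E'$ of the morphism to the stack ${\rm Bun}_G$ which sends $(D,h)$ to the corresponding modification of $E$. It is separated and of finite type.

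Given an \'etale divisor $\Lambda$ disjoint from $D$ and flags along $\Lambda$, we can {\it add trivial poles} to $z$. This gives a point of $Z_{\cL(\Lambda)}$ with the same $y$.

\medskip\noindent
{\bf Definition 2.1.1.} We say that $z$ is {\it $e$--general} if $\deg D\ge e+2g_X$ and if, for every effective geometric divisor $A$ of degree $\le e$, no non--zero section of $\g_E^*\otimes\omega(A)$ vanishes on the flags of $h$ at all points of $D$ outside $A$. These points form an open subscheme $Z^e_\cL$ of $Z_\cL$.

\st{Lemma 2.1.2.}{{\rm (i)} The scheme $Z^e_\cL$ is smooth over $|\cL|$. More precisely, let $z\in Z^e_\cL$ and $\deg A\le e$. Every infinitesimal deformation of $D$ in $|\cL|$ and of the germs of $(h,y)$ along $A$ is induced by a deformation of $z$, up to right multiplication by germs of $\cG$ congruent to $1$ modulo $A$.

{\rm (ii)} Adding trivial poles preserves $e$--generality. If $\deg\Lambda$ is large and the flags along $\Lambda$ are general, then the resulting point is $e$--general for any $z$.}

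\pf (i) Since $H$ and $Y$ are smooth over $X$, liftings across a small extension exist locally on $X$. The obstruction to gluing them lies in $H^1(X,\g_E(-A))$. At a point $x$ of $D$ outside $A$ we may change the residue of the local lifting. This changes the obstruction by the image of $L_\ell(x)/L_\ell$. By Serre duality, $e$--generality says that these images span.

(ii) The first assertion is clear. The pairs consisting of a divisor $A$ and a non--zero section form a family of bounded dimension. Each section has a bounded number of zeros, and at any other point outside $A$ it is a proper condition on the flag to be killed by it. A dimension count concludes the proof.

\medskip
In particular, at the generic point of a component of $Z^e_\cL$, any $[e/2]$ of the poles are independent generic points of $H$.

\sub{2.2. Existence of points}

Recall that a field is {\it large} if the rational points of a smooth connected variety are Zariski dense as soon as they exist. Separably closed fields and complete discretely valued fields are large.

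\st{Lemma 2.2.1.}{Suppose that $F$ is large, that $E$ and $E'$ are trivial at all closed points of $X$, and that $Y(F(X))\neq\emptyset$. Then for every $e$ we have $Z^e_\cL(F)\ne\emptyset$ if $\deg\cL$ is large.}

\pf Let $y\in Y(F(X))$, and let $x$ be a closed point, with completed local field $\widehat K_x$. The split group $\cG(\widehat K_x)$ is generated by its long root subgroups. Moreover, ${\rm SL}_2(\widehat K_x)$ is generated by ${\rm SL}_2(\widehat\cO_x)$ and an elementary matrix with entry $1/t$. Hence near its poles $y$ is a regular section times $\exp(c_1)\cdots\exp(c_m)$, with $c_j\in L_{\ell_j}(x_j)$. The closed points $x_j$ need not be distinct or separable.

Let $P$ be the smooth scheme of families $(D_j,\ell_j,c_j)$, where $D_j$ is an effective divisor of degree $\deg x_j$, and where $\ell_j$ and $c_j\in L_{\ell_j}(D_j)$ are given along $M\sum D_j$. We take $M$ large enough for these data to determine the coset of the product. Choose also a disjoint \'etale divisor $\Lambda$ of large degree and a formal section $\ell$ with general flags along it, and allow any residues in $L_\ell(\Lambda)/L_\ell$.

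We obtain a morphism from a neighbourhood of our point in $P\times\bA^{\deg\Lambda}$ to ${\rm Bun}_G$. By the proof of Lemma 2.1.2., its derivative along the second factor is surjective. So the fibre over $E'$ is smooth over $P$ at the $F$--point given by $y$. Since $F$ is large, the fibre has an $F$--point at which $\Lambda+\sum D_j$ is \'etale. This is an isomorphism with simple poles. Finally, add trivial poles with general flags along an \'etale divisor in the remaining linear system.

\sub{2.3. Rational parametrizations}

\st{Proposition 2.3.1.}{Suppose that $E$ and $E'$ are trivial over $F(X)$. There is a finite set $C\subset X$ such that the following holds for all large $e$ and all $\cL$. Let $\Lambda=\Lambda_1+\dots+\Lambda_N$ be an \'etale divisor disjoint from $C$, with all $\deg\Lambda_j$ large.

Then there is a geometrically integral variety $V$, covered by open subsets of affine spaces, and a morphism $V\to Z_{\cL(\Lambda)}$ with the following property. If $\eta$ is the generic point of a component of $Z^e_\cL$, then $\eta$, with suitable trivial poles added along $\Lambda$, lifts to $V(F(\eta))$.}

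\pf Fix trivializations of $E$ and $E'$ outside a finite set $C$. They identify $y$ with a rational map $g$ from $X$ to $G$. By Lemma 2.1.2. (i), for $e$ large the map $g$ attached to $\eta$ has the following properties.

\smallskip
(1) Near $D$ we have $g=k\,\theta^\vee(t)^{-1}k'$, with $k,k'$ regular and $t$ an equation of $D$, and each $\Delta_i(g)$ has a pole of the largest possible order $m_i=\langle\varpi_i,\theta^\vee\rangle$.

(2) The divisor $D$ avoids $C$, and along $C$ each $\Delta_i(g)$ has the same order as for a generic germ of a section of $Y$.

(3) Elsewhere, the zeros of the $\Delta_i(g)$ form disjoint \'etale divisors $D_i$. The divisors $D$ and $D_i$ avoid $\Lambda$.

\smallskip\noindent
Indeed, (1) and (2) are non--empty open conditions on jets of bounded order. A multiple or common zero at a given point is a condition of codimension two on the $1$--jet, which gives (3).

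It follows that $D_i$ lies in a linear system $|\cL_i|$ independent of $\eta$: the bundle $\cL_i$ is $\cL^{m_i}$ twisted by a fixed divisor supported on $C$. Fix a large integer $M$. Let $J$ parametrize divisors $D\in|\cL|$ and $D_i\in|\cL_i|$ together with the following $M$--jets, subject to (1)--(3): jets of $(t,k,k')$ along $D$, jets of a section of $Y$ along $C$, and jets of a map to $G$ along $D_i$ which sends $D_i$ to $B^-s_iB$.

The torsor $Y$ is trivial at the points of $C$, because $E$ and $E'$ reduce to a Borel subgroup. Any finite set of points of $G$ lies in a translate of $G^\circ$. Hence $J$ is locally a tower of open subsets of affine bundles over a product of projective spaces, and it is geometrically integral.

The functions $s(g)$ of Lemma 1.2.1. are regular outside $D+C+\sum D_i$. Their poles have bounded order on $J$. So there is an integer $M'$ such that, if $f$ agrees with $s(g)$ to order $M'$ along this divisor, then $\pi(f)$ has the same coset as $g$ along $D$ and is a regular section of $Y$ along $C+\sum D_i$. For $M$ large, the expansion of $s(g)$ to order $M'$ is a regular function on $J$.

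Let $V\to J$ parametrize the $N$--tuples $f$ of rational functions with these expansions, such that $f_j$ has at most simple poles along $\Lambda_j$ and no further poles. For $\deg\Lambda_j$ large this is an affine bundle. Near a point of $\Lambda_j$ we have $\pi(f)=a\exp(f_jv_j)b$ with $a,b$ regular. This is a simple pole, with flag spanned by ${\rm Ad}(b)^{-1}v_j$. Thus $f\mapsto\pi(f)$ defines a morphism $V\to Z_{\cL(\Lambda)}$. The tuple $f=s(g)$ is the required lifting of $\eta$.

\st{Corollary 2.3.2.}{Suppose that $E$ and $E'$ are trivial over $F_s(X)$, and let $e$ be large.

{\rm (i)} Let $\Lambda$ be an \'etale divisor of large degree avoiding a certain finite set. Adding trivial poles along $\Lambda$ sends all the geometric components of $Z^e_\cL$ into a single geometric component of $Z^e_{\cL(\Lambda)}$, and this component is defined over $F$.

{\rm (ii)} There is a finitely generated regular extension $\widetilde F/F$ such that $E$ and $E'$ are trivial over $\widetilde F(X)$.}

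\pf The flags along $\Lambda$ form a geometrically connected variety, so adding trivial poles induces a Galois equivariant map on geometric components. It is constant, by Proposition 2.3.1. over $F_s$. This proves (i). Now apply (i) to the pairs $(E,G)$ and $(E',G)$; the schemes involved are non--empty by Lemma 2.2.1. over $F_s$. The function field of the product of the two components satisfies (ii).

\sect{\S 3. Rational curves on $Z_\cL$}

Fix an \'etale divisor $A_0$ with $H^0(X,\g_E(-A_0))=0$. In this section we only consider poles outside $A_0$.

\sub{3.1. Interpolation of flags}

The point of the next lemma is that a section can be made to pass through $r$ flags at a cost in degree of less than $2r$.

\st{Lemma 3.1.1.}{There exist an integer $r\ge 2g_X+2$ and a section $\ell$ of $\cF_E$ over $X_{\overline F}$ such that

{\rm (i)} $H^1(X,\ell^*T_{\cF_E/X}(-A))=0$ for all effective $A$ of degree $\le r+1$;

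{\rm (ii)} $0<-\deg L_\ell<2r-4g_X-\deg A_0$;

{\rm (iii)} $\ell$ has positive intersection number with every prime divisor of $\cF_E$ that dominates $X$.}

\pf Take a section $\ell_0$ and an effective divisor $A$ of degree $a$. Attach $m$ general conics to $\ell_0$ at general points, and let ${\cal N}$ be the normal bundle of this comb. Its restriction to each conic is a sum of copies of $\cO(1)$. Its restriction to $\ell_0$ is obtained from the normal bundle of $\ell_0$ by allowing poles in the directions of the conics (cf. [GHS 03], \S 2). By 1.2. (c), we have $H^1({\cal N}|_{\ell_0}(-A))=0$ for $m$ large.

Hence $H^1$ still vanishes after twisting ${\cal N}$ down by $A$ and by one point on each conic. The comb therefore deforms to a section $\ell$ such that $H^1(\ell^*T_{\cF_E/X}(-A'))=0$ for some $A'$ of degree $m+a$. By Riemann--Roch, (i) holds with $r=m+a-g_X-1$. We have $\deg L_\ell=\deg L_{\ell_0}-2m$, so (ii) holds if $a$ and $m$ are large.

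Now repeat the construction, starting from a section $\ell_0$ that already satisfies (i). It meets every prime divisor non--negatively, and the conics meet the dominant ones positively. This gives (iii).

\medskip
We fix $r$, and call the sections satisfying (i)--(iii) {\it good}. By (i), the scheme of good sections is smooth over the scheme of jets along any divisor of degree $\le r+1$.

\sub{3.2. Lines}

Let $\ell$ be a good section. If $J$ is an \'etale divisor and $c\in L_\ell(J)/L_\ell$, set
$$\Theta(J,c)=(\partial c,\ \cO(J))\in H^1(X,L_\ell(-A_0))\times\Pic(X).$$
At a point $x\in J$ with $c_x\neq0$, differentiation identifies the deformations of $(x,c_x)$ with $L_\ell(2x)/L_\ell$. We write $\xi$ for the linear form giving the displacement of $x$.

\st{Lemma 3.2.1.}{If $\deg J\ge r-1$, and $r-1$ of the residues of $c$ are general, then $\Theta$ is smooth at $(J,c)$.}

\pf We may assume that $\deg J=r-1$. A linear form vanishing on the image of the differential is a pair $(a,w)\in H^0(\omega\otimes L_\ell^{-1}(A_0))\times H^0(\omega)$ such that
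$$a(x)=0,\qquad c_xa'(x)+w(x)=0\qquad\hbox{for all }x\in J.$$
It suffices to find one $c$ for which this system has only the zero solution. Take $c_x=0$ at $2g_X$ points, and $c_x\ne0$ at the others. The former equations give $w=0$. Then $a$ vanishes doubly at the other points, so $a=0$ by 3.1.1. (ii).

\medskip
Let $z=(D,h,y)\in Z_\cL$ and let $J\subset D$ have degree $r$. Suppose that the poles along $J$ are of the form $(\ell,c)$ for a good section $\ell$, and that $\Theta$ is smooth at $(J,c)$. Consider the pairs $(J',c')$ with $J'\in|J|$ disjoint from $D-J$, and with $c'$ having the same class as $c$ in $H^1(L_\ell)$. If $0\to L_\ell\to{\cal V}\to\cO\to0$ represents this class, these pairs correspond to rational splittings. So they form an open subset of $\bP(H^0({\cal V}(J)))$. This space has the expected dimension, by the smoothness of $\Theta$.

For each such pair, let $f$ be the rational section of $L_\ell$ with principal part $c'-c$. Then $y\exp(f)$ has simple poles $(\ell,c')$ along $J'$, and its poles along $D-J$ are those of $z$ translated by $\exp(f)$. We obtain a rational map from the projective space to $Z_\cL$, regular at $(J,c)$ and sending it to $z$.

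We call the images of the lines through $(J,c)$ the {\it lines through $z$}. By 3.1.1. (i), they are parametrized by an $F$--scheme which is smooth over $Z_\cL$.

\sub{3.3. The tangent vectors of the lines}

Let $h$ be a non--trivial simple pole, written $\exp(v/t)$ with $v$ constant in a local trivialization. The principal parts of $y^{-1}\delta y$, for the first order deformations of a germ $y$ with pole $h$, are the principal parts of ${\rm Ad}(\exp(-v/t))u+\xi v/t^2$, with $u$ regular. They form the space
$$\cT_h=\{\,a/t^2+b/t\ |\ a\in\langle v\rangle,\ b\in[v,\g]\,\}.$$
The displacement $\xi$ of the pole is the linear form given by $\xi v=a+\frac12[v,b]$. By 1.2. (a), the space $\cT_h$ is spanned by the subspaces $L_\ell(2x)/L_\ell$, where $\ell$ has a general $1$--jet through the flag of $h$.

Let $h_1,\dots,h_m$ be independent generic points of $H$. Set
$$Q_m={\rm Ker}\Big(\bigoplus_{i\le m}\cT_{h_i}\to H^1(\g_E(-A_0))\oplus H^1(\cO_X)\Big),$$
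where the second component is the variation of the divisor class. Let $Q'_m\subset Q_m$ be the span of the kernels of $d\Theta$, for all subsets $J$ of $r$ of the poles and all good sections $\ell$ carrying them.

\st{Proposition 3.3.1.}{We have $Q'_m=Q_m$ for $m$ large.}

\pf Let ${\cal A}_m\subset\bigoplus\cT_{h_i}^*$ be the annihilator of $Q'_m$. It is defined over the field of definition of the $h_i$, since the sections $\ell$ vary in smooth schemes. By Lemma 3.2.1., for $m\ge r$ the space $Q'_m$ projects onto each $\cT_{h_i}$. Hence the restriction ${\cal A}_{m+1}\to{\cal A}_m$ is injective, and it is bijective for $m\ge m_0$, say.

Let $\varphi\in{\cal A}_m$ with $m\ge m_0$, and work over an algebraically closed field over which $\varphi$ and the $h_i$ are defined. The unique extension of $\varphi$ to one more generic pole $h$ is a rational section $h\mapsto\varphi(h)$ of $\cT^*$ on $H$. Its values at any $r$ independent generic poles form an element of ${\cal A}_r$.

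Let $\ell$ be the generic point of a component of the scheme of good sections. Then $r$ independent generic poles of the form $(\ell,c)$ are independent generic points of $H$. So the values of $\varphi$ at these poles kill ${\rm Ker}(d\Theta)$. Thus there are $a_\ell\in H^0(\omega\otimes L_\ell^{-1}(A_0))$ and $w_\ell\in H^0(\omega)$ such that at each of them
$$\varphi(h)(u)={\rm Res}_x(a_\ell u)+w_\ell(x)\,\xi(u)\qquad\hbox{for }u\in L_\ell(2x)/L_\ell.\leqno(*)$$
By Lemma 3.2.1., any $r-1$ of the poles determine $(a_\ell,w_\ell)$. Changing one pole at a time, we see that this pair depends on $\ell$ only.

Restrict $\varphi(h)$ to the line $L(x)/L\subset\cT_h$, on which $\xi$ vanishes. This gives a rational section $\Phi$ of $L^{-1}\otimes\omega(A_0)$ on $H$. By $(*)$ it comes from $\cF_E$, and $\ell^*\Phi=a_\ell$ is regular. The section $\ell$ meets every prime divisor of $\cF_E$, and avoids every closed subset of codimension two. Hence $\Phi$ is regular, and by 1.2. (b) it is a global section of $\g_E^*\otimes\omega(A_0)$. It defines a linear form vanishing on $Q_m$. Subtracting this form, we may assume that $a_\ell=0$.

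Now $(*)$ shows that for generic $x$ the value $w_\ell(x)$ depends only on the $1$--jet of $\ell$ at $x$. A regular differential is determined by its values at $g_X$ generic points. So $w_\ell(x)$ also depends only on the $1$--jets of $\ell$ at $g_X$ other points. All these jets are independent, by 3.1.1. (i). Therefore $w_\ell$ does not depend on $\ell$. Subtracting the corresponding form, which also vanishes on $Q_m$, we get $\varphi(h)=0$ for generic $h$.

The extension of $\varphi$ to ${\cal A}_{2m}$ is then zero at the last $m$ poles. By injectivity of restriction, $\varphi=0$. Hence ${\cal A}_m$ is the annihilator of $Q_m$, as claimed.

\st{Corollary 3.3.2.}{Let $e$ be large. Let $z$ be the generic point of a component of $Z^e_\cL$, or the result of adding to it trivial poles with generic flags along a fixed \'etale divisor. Then the tangent vectors to the lines through $z$ span the tangent space at $z$.}

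\pf Choose a set $I$ of $m_0$ of the original poles. Let $x$ be any other pole, and let $J$ consist of $x$ and $r-1$ points of $I$. The flags along $J$ are generic, so they lie on good sections, and the $1$--jet at $x$ can be chosen general.

By Lemma 3.2.1., the corresponding lines move the position and the residue at $x$ arbitrarily. As the $1$--jet varies, they span all the deformations of the germ at $x$, modulo right multiplication by regular germs of $\cG$. For a non--trivial pole this is the description of $\cT_h$ above. For a trivial pole, note that the flag moves along $\ell$ together with the position. At the poles outside $J$, these lines act by right multiplication by regular germs.

We are thus reduced to the tangent vectors given by a rational section $y^{-1}\delta y$ of $\g_E$ which is regular outside $I$. By the smoothness of $\Theta$, the lines with $J\subset I$ give sections with arbitrary values in $L_\ell|_{A_0}$. As $\ell$ varies, these values span $\g_E|_{A_0}$. So we may assume that the section vanishes on $A_0$. Such tangent vectors form the space $Q_{m_0}$, and Proposition 3.3.1. applies.

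\sect{\S 4. A local--global principle over an infinite field of constants}

\sub{4.1. Statement}

In this section $k$ is the ${\bf Z}_p$--extension of a finite field. By the Lang--Weil estimates, every geometrically integral $k$--variety has a $k$--point. Let $\sigma$ be a topological generator of ${\rm Gal}(\overline k/k)$, and let $k_n$ be the extension of degree $n$; it exists if and only if $n$ is prime to $p$. Let $B$ be a smooth projective geometrically connected $k$--curve. Set $F=k(B)$, $F_n=Fk_n$ and $F'=F\overline k$.

\medskip\noindent
{\bf Definition 4.1.1.} A smooth geometrically integral $F$--variety $Z$ is {\it spanned} if there are a smooth $F$--scheme $T$ of finite type and a rational map $\phi:T\times\bP^1\rto Z$, defined along $T\times0$ and inducing a smooth morphism $T\times 0\to Z$, such that the tangent vectors at $0$ of the curves through a general point of $Z$ span the tangent space.

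\medskip
A rational function on $Z_{\overline F}$ that is constant on all these curves is constant. Otherwise we could extract $p$--th roots until its differential is non--zero. In particular $Z_{\overline F}$ has trivial Albanese variety, and its Picard group is finitely generated.

\st{Theorem 4.1.2.}{Let ${\cal C}$ be a class of spanned varieties. Suppose that for every $Z\in{\cal C}$, with generic point $\eta$, there is a rational map $j:Z\rto Z'$ with $Z'\in{\cal C}$ such that

{\rm (a)} over $F'$, the map $j$ is the composite of a rational map to an open subset of an affine space and a morphism from this open subset to $Z'$;

{\rm (b)} for some finitely generated regular extension $\widetilde F/F$, the point $j(\eta)$ is $R$--equivalent over $\widetilde F(Z)$ to a point of $Z'(\widetilde F)$;

{\rm (c)} over some separable extension of $F(Z)$, the point $j(\eta)$ is $R$--equivalent to a point lying over the generic point of $Z'$.

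If some member of ${\cal C}$ has points in all the completions $F_v$, then some member of ${\cal C}$ has an $F$--point.}

\sub{4.2. The Brauer--Manin condition}

Let $Z^\circ$ be a dense affine open subset of a spanned variety, and let $U$ be the lattice $F'[Z^\circ]^\times/F'^\times$. Spread $Z^\circ$ out to a smooth scheme $\cZ^\circ$ over $B-\Sigma_0$, with geometrically integral fibres, such that $U$ is represented by units on $\cZ^\circ_{\overline k}$.

Let $\Sigma\supset\Sigma_0$ be finite, and let $z_v\in Z^\circ(F_v)$ for $v\in\Sigma$. For such a unit $u$, set $\deg z(u)=\sum_b\ord_b\,u(z_v)$, where $b$ runs over the geometric points above all $v\in\Sigma$. This defines an element $\deg z$ of $U^*:={\rm Hom}(U,{\bf Z})^\sigma$. A single point $z_v$ with $v\notin\Sigma_0$ defines $\deg z_v\in U^*$ in the same way.

\st{Lemma 4.2.1.}{Let $j:Z_0\rto Z_1$ be a rational map of spanned varieties satisfying {\rm (b)}. Suppose that $Z_0(F_v)\neq\emptyset$ for all $v$, and let $Z^\circ\subset Z_1$. Then there are arbitrarily large finite sets $\Sigma$ and families $(z_v)_{v\in\Sigma}$ in $Z^\circ$ with $\deg z=0$.}

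\pf We start with a remark. Let $D$ be a prime divisor on a smooth $F$--variety $P$. For a rational function $u$ on $P_{F'}$, let $\lambda_D(u)$ be the sum of its orders along the components of $D_{F'}$. Given finitely many $u$, there are infinitely many $v$ and points $z\in P(F_v)$ with $\sum_{b|v}\ord_b\,u(z)=\lambda_D(u)$. Indeed, spread $P$ and $D$ out, and let $k_D$ be the field of constants of $D$. A general $k_D$--point of the spread--out divisor lies over a place with residue field $k_D$. Take a germ of a section transversal to the divisor at that point.

Call a Brauer class on an open subset of $P$ {\it negligible} if it is split by $F'$ and vanishes on all $F_v$--points for almost all $v$. Generically it is a cyclic algebra $(k_n/k,u)$, and the remark shows that $n$ divides every $\lambda_D(u)$. So it has no residues, and it extends to $P$. By continuity, its pull--back to any smooth variety mapping to $P$ is again negligible.

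\medskip
{\it Negligible classes on $Z_1$ are constant on $Z_0$.} Let $\beta$ be such a class. It is unramified, hence constant, along each of the rational curves in (b). So $j^*\beta$ becomes constant over $\widetilde F$. Shrink $Z_0$ so that its geometric Picard group vanishes, and let $U_0$ be its lattice of geometric units modulo constants. Since $\beta$ has order prime to $p$, we may pass to perfect closures. By the Hochschild--Serre sequence, $j^*\beta$ is constant if and only if its image in $H^2(F,U_0)$ vanishes, and likewise over $\widetilde F$. As $U_0$ is torsion free and $\widetilde F/F$ is regular, $H^2(F,U_0)\to H^2(\widetilde F,U_0)$ is injective. This proves the assertion.

\medskip
{\it A subgroup of finite index prime to $p$.} Let $\phi:T\times\bP^1\rto Z_1$ span $Z_1$. The prime divisors $D$ outside $\phi^{-1}(Z^\circ)$ that dominate a component of $T$ give elements $\lambda_D\in U^*$. These satisfy a relation with positive coefficients, because a principal divisor on $\bP^1$ has degree zero. So the monoid $U_1^*$ that they generate is a group.

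Suppose that $u\in U$ is killed modulo $p$ by $U_1^*$. We show that it is killed modulo $p$ by $U^*$; this implies that $U^*/U_1^*$ is finite of order prime to $p$. Taking a norm, we may assume that $u\in F[Z^\circ]^\times$. Then $\phi^*u$ is a function on $T$ times a $p$--th power. Hence the absolute differential $du/u$ kills the vertical tangent vectors. So it equals $a\,db$, with $b\in F$ a separating element. The function $a$ is constant on the curves, hence $a\in F$. The form $a\,db$ is fixed by the Cartier operator, so it is logarithmic. Therefore $u\in pU$.

\medskip
{\it End of the proof.} Let $Q\subset U^*/U_1^*$ be generated by the classes which are of the form $\deg z_v$ for infinitely many $v$. Choose $\Sigma$ so large that no other class occurs outside $\Sigma$. For $v\in\Sigma$, choose $z_v\in Z^\circ(F_v)$ close to the image of a point of $Z_0(F_v)$.

A character of $U^*/U_1^*$ vanishing on $Q$ can be written $\lambda\mapsto\lambda(u)/n$ with $n$ prime to $p$. Taking a norm, we may assume that $u\in F[Z^\circ]^\times$. The class $(k_n/k,u)$ vanishes on all $F_v$--points with $v\notin\Sigma$. It is negligible, hence constant on $Z_0$. By reciprocity, the sum of its invariants at the $z_v$, $v\in\Sigma$, is zero. In other words, the character vanishes on $\deg z$.

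There are finitely many such characters, so for $z_v$ close enough the class of $\deg z$ lies in $Q$. Adding points at new places, we first bring $\deg z$ into $U_1^*$, and then, by the initial remark, to $0$.

\sub{4.3. Models}

A {\it model} of $Z$ is an integral scheme $\cZ$, smooth and of finite type over $B$, whose generic fibre contains $Z$ as an open subscheme. It need not be proper or separated. The following well--known blowing--up argument replaces resolution of singularities.

\st{Lemma 4.3.1.}{Let $P$ be smooth and of finite type over $B$, and let $\phi:P\rto\cZ$ be a rational $B$--map. Then $\cZ$ is open in a model to which $\phi$ extends outside a closed subset of codimension two.}

\pf We treat one prime divisor of $P$ at a time. Let $\zeta\in\cZ$ be the image of the generic point. If the divisor induces the trivial valuation on $k(\zeta)$, there is nothing to do. Otherwise it induces a divisorial valuation. Its ring $O$ is essentially of finite type over $k$. So there is a local ring $R$, essentially of finite type over $B$, with a prime $\mathfrak p$ such that $R_{\mathfrak p}=\cO_{\cZ,\zeta}$ and $R/\mathfrak p=O$.

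Let $t\in R$ lift a uniformizer, and let $c$ be the height of $\mathfrak p$. The $O$--module $\mathfrak p/\mathfrak p^2$ has rank $c$. Hence $\mathfrak p$ has generators $x_1,\dots,x_c,y_1,\dots,y_m$ with $t^{a_i}y_i\in\mathfrak p^2$. Replacing $R$ by the localization of $R[\mathfrak p/t]$ at $(t,\mathfrak p/t)$ preserves $R_{\mathfrak p}$ and $O$, and lowers each positive $a_i$ by one. After finitely many steps $\mathfrak p$ has $c$ generators, and $R$ is regular. It is then smooth over $k$. It is also smooth over $B$, since the smooth morphism $P\to B$ factors through it. Spread $R$ out, and glue it to $\cZ$ along a neighbourhood of $\zeta$.

\medskip
The lemma applies to maps defined over $k_n$, by viewing their source as a $k$--scheme.

\sub{4.4. Combs}

A {\it curve} in $\cZ$ is a $B$--morphism $f:C\to\cZ_{\overline k}$, where $C$ is obtained from $B_{\overline k}$ by attaching trees of rational curves. The curves form an algebraic stack, locally of finite type. A rational curve in a fibre is {\it very free} if $T_{\cZ/B}$ is ample on it. We only use deformation theory, for which properness and separatedness of $\cZ$ play no role.

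\st{Lemma 4.4.1.}{Let $\tau$ be an open subscheme of the scheme of very free curves, and let $\cW\subset\cZ_{\overline k}$ be the open set that it sweeps out. Suppose that every component of $C$ meets $\cW$, and let $A$ be an effective divisor in the smooth locus of $C$. After attaching suitable teeth from $\tau$, the deformations of $f$ with prescribed jets along $A$ are unobstructed, and the general one has smooth source. The same holds for a rational curve in a fibre.}

\pf Attaching very free teeth does not change $H^1(C,f^*T_{\cZ/B}(-A))$. Smoothing the node at which a tooth with tangent vector $w$ is attached contributes the class of the principal part $w/t$ to this group. The tangent vectors of the members of $\tau$ through a point of $\cW$ span the vertical tangent space. By Serre duality, we can choose finitely many teeth whose classes span, even after any one of them is omitted. Then the deformations are unobstructed and every node can be smoothed (cf. [GHS 03], \S 2).

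\st{Lemma 4.4.2.}{Let $j:Z\rto Z'$ satisfy {\rm (c)}, with $Z'$ spanned. There are a model $\cZ'$ and an irreducible $\sigma$--stable family $\tau$ as above, such that $j(\eta)\in\cW$ and the evaluation $\tau\to\cZ'_{\overline k}$ at $0$ has geometrically irreducible generic fibre.}

\pf By Lemma 4.3.1., choose a model in which the general spanning curves and the curves occurring in (c) are complete. The spanning curves are free. A general chain of sufficiently many of them with fixed origin has a smooth end point map, so it deforms to a very free curve. By Lemma 4.4.1., a complete rational curve which meets the locus swept out by very free curves is contained in it. So this locus contains $j(\eta)$.

We conclude as in [Ko 00]. Take a $\sigma$--stable family of finite type of very free curves which contains a curve through $j(\eta)$. In each component of its fibre over the geometric generic point of $\cZ'$ choose one curve, and join all these by a contracted component. This tree is a smooth point of the space of curves through the generic point. The component on which it lies does not depend on the choices, so it is Galois invariant. It therefore defines a $\sigma$--stable family $\tau$ with geometrically irreducible generic fibre. One of the branches can be chosen through $j(\eta)$, and the tree can be smoothed keeping that point fixed.

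\medskip
The family $\tau$ keeps these properties if the model is enlarged, or changed over finitely many places. We fix $\tau$, and say that a curve is {\it admissible} if all its components meet $\cW$.

\st{Lemma 4.4.3.}{If $f$ and $\sigma f$ lie in a connected family of admissible curves, then $Z'(F)\ne\emptyset$.}

\pf Let $c$ be a component of the stack of curves whose general member is an unobstructed section, and whose members dominate $\cZ'$. The combs formed by an unobstructed member of $c$ and one tooth from $\tau$ form an irreducible family, since evaluation is smooth with geometrically irreducible generic fibre. They are unobstructed, so they lie on a unique component $c+\tau$.

By Lemma 4.4.1., an admissible curve $f$ with $m$ suitable teeth lies on a unique component $c_m$ of this kind. Put $c_{m+1}=c_m+\tau$, and so on. Two choices of teeth give the same $c_m$ for large $m$, as one sees by attaching both sets. Teeth deform with $f$, and unobstructedness is an open condition. So the germ of the sequence $(c_m)$ is constant in connected families.

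Under our hypothesis, $c_m$ is therefore $\sigma$--stable for large $m$. A dense open subset of it is a geometrically integral $k$--variety of sections, and it has a $k$--point.

\sub{4.5. Proof of Theorem 4.1.2.}

Choose maps $j_i:Z_i\rto Z_{i+1}$ for $i=0,1,2$ as in the theorem, where $Z_0$ has points in all completions. For $i=1,2$, write $j_i=\rho_i\circ\iota_i$ over some $F_n$ as in (a), and regard the source of $\rho_i$ as an open subset of a projective space $\bP_i$. Choose models $\cZ_2,\cZ_3$ as in Lemma 4.4.2., with open sets $\cW_2,\cW_3$. Enlarge them so that $\rho_i$ is defined on $\bP_i\times B$ outside codimension two.

Let $Z_2^\circ\subset Z_2$ be a dense open subset on which $\iota_2$ is defined and $\rho_2\iota_2$ is a morphism to $\cW_3$. Let ${\cal D}$ be the set of prime divisors of the generic fibre of $\cZ_{2,\overline k}$ outside $Z_2^\circ$. For $D\in{\cal D}$, let $\deg_D$ denote the intersection number with the closure of $D$.

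\medskip
{\it Step 1. A section with $\sigma$--invariant intersection numbers.} For $D\in{\cal D}$ choose a rational section $t_D$ of $\cO(D)$, invertible at the image of the generic point of $Z_1$, such that $\sigma t_D=t_{\sigma D}$. Let $A^\circ\subset\bP_1$ be an open subset of the affine space which contains the generic point of $\iota_1(Z_1)$, and on which $\rho_1$ maps to $\cW_2$ and all $\rho_1^*t_D$ are invertible. Let $Z^\circ\subset Z_1$ be a dense affine open subset mapped into $A^\circ$.

Take $\Sigma$ and $(z_v)$ as in Lemma 4.2.1., with $\Sigma$ so large that all these data spread out over $B-\Sigma$ and the fibres of $\cZ_2$ there are geometrically integral. For $v\in\Sigma$, N\'eron's smoothening process ([BLR 90], Chapter 3) gives a smooth model at $v$ of an affine open subset of $Z_2$ to which $j_1(z_v)$ extends. Replace the fibre of $\cZ_2$ at $v$ by the component through which this point passes. Now all the fibres of $\cZ_2$ are geometrically integral.

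Let $f:B_{\overline k}\to\bP_1$ be a general map of large degree which approximates $\iota_1(z_v)$ closely at all points above $\Sigma$. Then $\rho_1f$ is an admissible section of $\cZ_2$. We compute its degrees with the sections $t_D$. The points above $\Sigma$ contribute a number $e_D$ which depends only on the $j_1(z_v)$, so $e_{\sigma D}=e_D$.

Let $\Gamma$ be a hypersurface of $\bP_1$ outside $A^\circ$, other than the hyperplane at infinity. Its affine equation pulls back to a unit on $Z^\circ$. Since $\deg z=0$, the map $f$ meets $\Gamma$ over $B-\Sigma$ exactly $a\deg\Gamma$ times, where $a$ is the corresponding number for the hyperplane at infinity. Hence
$$\deg_D(\rho_1f)=e_D+a\deg_D(l),$$
where $l$ is the image of a general line in a general fibre of $\bP_1\times B$.

By Lemma 4.4.1., after adding teeth both $\rho_1f$ and $l$ deform to free curves through a general point. Attach to the first one $a$ copies of each of the conjugates of the second one by $\sigma,\dots,\sigma^{n-1}$. Add more teeth, and smooth. The degrees of the teeth are $\sigma$--invariant. We obtain a section $s$ with $\deg_{\sigma D}s=\deg_Ds$ for all $D\in{\cal D}$, and with $H^1(s^*T_{\cZ_2/B}(-2b))=0$ for all $b$.

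\medskip
{\it Step 2. An irreducible family.} Spread $Z_2^\circ$ out to an open subscheme $\cZ_2^\circ\subset\cZ_2$ on which $\rho_2\iota_2$ is a morphism to $\cW_3$. The prime divisors outside it, which we call {\it boundary divisors}, are the closures of the elements of ${\cal D}$ and finitely many fibres. Enlarge $\cZ_3$ so that $j_2$ is defined at their generic points.

Deforming $s$, we may assume that $s$ and $\sigma s$ meet the boundary divisors transversally at general points. We may also assume that $s$ passes through a general $k$--point $z_*$ of $\cZ_2^\circ$, lying over $b_*\in B(k)$. Then $\sigma s$ passes through $z_*$ too. By Step 1, the sections $s$ and $\sigma s$ meet each boundary divisor the same number of times. In particular, $\iota_2s$ and $\iota_2\sigma s$ have the same degree.

Fix a large $M$. Let $J$ be the variety of families of $M$--jets of sections of $\cZ_2$, at distinct points $b_i\ne b_*$, transversal to the boundary at general points, with that number of jets for each boundary divisor. It is irreducible. Let $V$ parametrize a point of $J$ and a map $f:B_{\overline k}\to\bP_2$ of degree $d$ such that $f(b_*)=\iota_2(z_*)$, and whose jet at each $b_i$ is the image under $\iota_2$ of the given one. For $d$ large, $V$ is open in a projective bundle over $J\times\Pic^d(B)$. So it is irreducible.

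We claim that $\rho_2f$ extends across the points $b_i$, in the whole family. Let $\zeta$ be the generic point of a boundary divisor, and let ${\rm Spec}\,R$ be an affine neighbourhood of $j_2(\zeta)$. The pull--backs by $\rho_2$ of generators of $R$ are regular at the generic point of $\iota_2(\cZ_2)$. So near $\iota_2(\zeta)$ they can be written $q_\nu/q$ with $\iota_2^*q\neq0$. We may assume that $\rho_2$ maps the locus $q\ne0$ into ${\rm Spec}\,R$. Let $\mu$ be the order of $\iota_2^*q$ at $\zeta$, and take $M>\mu$. If $t$ is a local equation of $b_i$, then $f^*q$ is $t^\mu$ times a unit, and every $f^*q_\nu$ is divisible by $t^\mu$. This proves the claim.

It also shows that the maps $f$ which avoid the indeterminacy locus of $\rho_2$ away from the $b_i$ form an open subset $V^\circ$. It parametrizes admissible sections $\rho_2f$ of $\cZ_3$ through $j_2(z_*)$.

\medskip
{\it Step 3. Degeneration.} Write $\iota_2s$ as a tuple $f_0$ of sections of a line bundle. Let $u$ be a section of another line bundle with $m=d-\deg\iota_2s$ general simple zeros. Consider the maps $uf_0+\epsilon f_1$, where $f_1$ is general among the tuples vanishing at $b_*$ and to order $M+1$ at the $b_i$. For general $\epsilon$ they lie in $V^\circ$. At $\epsilon=0$ they degenerate to $\iota_2s$ with a general line attached at each zero of $u$, and these lines avoid the indeterminacy locus of $\rho_2$. The same applies to $\sigma s$.

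Now slide the $m$ lines to the point $b_*$. They become a bunch $\cal R$ of lines through $\iota_2(z_*)$, joined by a contracted component. We may choose the lines over $k_n$, and we also write $\cal R$ for the image of the bunch in $\cZ_3$. We have shown that $j_2s\cup{\cal R}$ and $j_2\sigma s\cup{\cal R}$ lie in a connected family of admissible curves, all with a marked smooth point mapping to $j_2(z_*)$.

Since $j_2(z_*)$ is a $k$--point, we can attach $\sigma{\cal R},\dots,\sigma^{n-1}{\cal R}$ at the marked point throughout this family. The different ways of joining the teeth by contracted components form a connected family. Hence
$$j_2s\cup{\cal R}\cup\sigma{\cal R}\cup\dots\cup\sigma^{n-1}{\cal R}$$
is connected to its conjugate by $\sigma$ through admissible curves. By Lemma 4.4.3., we have $Z_3(F)\neq\emptyset$. This proves Theorem 4.1.2.

\sect{\S 5. Cyclic descent}

Let $K$ be an infinite field, and let $K_1/K$ be a cyclic extension of degree $p$, with generator $\sigma$. Let $G'$ be a strongly inner form of $G$ over $K$, and set $G_1={\rm R}_{K_1/K}(G')$. We use the norm $Nz=z\,\sigma(z)\cdots\sigma^{p-1}(z)$, familiar from the theory of base change.

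\sub{5.1. The torsor attached to an element with regular norm}

Let $\Omega\subset G_1$ be the open $K$--subvariety where $Nz$ is regular and the centralizer of its semisimple part has semisimple rank $\le1$. Its complement has codimension $\ge2$, because $N$ is geometrically a product map and the irregular elements of $G$ have codimension three [St 65].

Let $O$ be a henselian local $K$--algebra, for instance a field, and set $O_1=O\otimes_KK_1$. Let $z\in\Omega(O)$ and $x=Nz$. The centralizer of $x$ is smooth and commutative. The automorphism ${\rm Int}(z)\circ\sigma$ descends it to an $O$--group $J$, and $x\in J(O)$.

\st{Lemma 5.1.1.}{There exists $u\in J(O_1)$ with $N(uz)=1$. The class $\varphi(z)\in H^1(O,G')$ of the cocycle $uz$ does not depend on $u$.}

\pf We have to show that $x$ is a norm from $J(O_1)$, and that $H^1(\langle\sigma\rangle,J(O_1))=0$. By Hensel's lemma we may assume that $O$ is a field, and then that $O_1$ is a field. Both obstructions are killed by $p$, so we may replace $O$ by an extension of degree prime to $p$. Hence we may assume that $G'$ and the maximal torus $S$ of $J$ are split.

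Then $J/S$ is built from a finite group of order prime to $p$ and possibly a root group ${\bf G}_a$. These have trivial Tate cohomology. So the assertion on $H^1$ follows from Hilbert's Theorem 90. Moreover, $x$ is a norm if $\chi(x)$ is a norm for all characters $\chi$ of the Levi subgroup $Z(S)$, since these have index at most two among the characters of $S$.

It suffices to take $\chi$ dominant for a parabolic subgroup with Levi factor $Z(S)$. Such a subgroup is stable under ${\rm Int}(z)\circ\sigma$. So the line that it fixes in the irreducible representation of highest weight $\chi$ is stable under the semilinear operator $z\sigma$. On this line $(z\sigma)^p$ acts by $\chi(x)$. Therefore $\chi(x)$ is a norm.

\sub{5.2. Descent}

\st{Theorem 5.2.1.}{If $G'(K_1)/R$ is locally finite, then every $G'$--torsor which is trivial over $K_1$ is trivial. The hypothesis holds if $G$ is not of type $E_8$.}

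\pf The last assertion follows from Lemma 1.3.1. and M. Hall's theorem that groups of exponent six are locally finite [H 58].

Let $z\in G'(K_1)$ with $Nz=1$. The conjugates of its class generate a finite $\sigma$--stable subgroup of $G'(K_1)/R$. Its order is prime to $p$, by Lemma 1.3.1. By Sylow's theorem, we may replace $z$ by a cohomologous cocycle which is $R$--trivial.

Choose $R$--trivial $K$--points $x_0$ of the twisted group ${}_zG'$ and $x_1$ of $G'$ whose $p$--th powers are regular semisimple. Then $z_0=x_0z$ and $z_1=x_1$ lie in $\Omega(K)$. We have $\varphi(z_0)=[z]$ and $\varphi(z_1)=1$. There is a rational map $\gamma:\bA^1\rto G'$ over $K_1$ with $\gamma(0)=z_0$ and $\gamma(1)=z_1$.

A suitable product of quasi--trivial tori gives a smooth morphism $\psi$ from a neighbourhood of $0$ in some $\bA^m$ to $G'$, with $\psi(0)=1$. For general $(a,v)\in K_1\times K_1^m$, set
$$\gamma_1(t)=\gamma(t+at(1-t))\,\psi(t(1-t)v).$$
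We regard $\gamma_1$ as a rational map $\bA^1_K\rto G_1$. Geometrically, its $p$ components depend on independent general parameters. So their sets of indeterminacy are disjoint. It follows that the closed points where $\gamma_1$ is not defined by this formula split in $K_1$. For fixed $t\neq0,1$ the value of $\gamma_1$ is a smooth function of $v$. So at all other points $\gamma_1$ avoids the complement of $\Omega$.

The torsor $\varphi(\gamma_1)$ over $K(t)$ is trivial over $K_1(t)$. It is unramified at every closed point of $\bA^1_K$. At the split points this is clear, and at the others it follows from Lemma 5.1.1. So it extends to a torsor on $\bA^1_K$ with fibres $\varphi(z_0)$ and $\varphi(z_1)$ at $0$ and $1$. Over $K_s$ this torsor is generically trivial, hence reduces to a Borel subgroup, hence is trivial. By the theorem of Raghunathan and Ramanathan [RaR 84], it is constant. Therefore $[z]=1$.

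\sect{\S 6. Local conditions}

\sub{6.1. Tame ramification}

We recall some Bruhat--Tits theory (cf. [BT 87]). Let $K=\kappa((t))$. A standard parahoric subgroup of $G(K)$ has a Levi factor $M$, a split connected reductive group, which is semisimple if the parahoric subgroup is maximal. In that case there are a cocharacter $\lambda$ and an integer $m$, prime to $p$ and depending only on $G$, such that $\lambda(t^{1/m})$ conjugates $M$ to the centralizer of $\lambda(\mu_m)$.

Every $G$--torsor $E$ over $K$ is trivial over the maximal unramified extension. Indeed, it comes from a maximal torus ([St 65], [BS 68]), whose $H^1$ is killed by $|W|$, and this field has cohomological dimension one at all primes $\neq p$. The twisted Galois action on the building preserves types, so it fixes a vertex. Hence $E$ comes from an $M$--torsor over $\kappa$, with $M$ semisimple. In particular, $E$ extends to the stack of $m$--th roots of $t$.

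In the same way, every parahoric subgroup of ${\rm Aut}(E)(K)$ is the semidirect product of its pro--unipotent radical and of $M'(\kappa)$, where $M'$ is an inner form of a standard Levi factor and $M'_K\subset{\rm Aut}(E)$.

\medskip
Now let $S$ be a smooth projective surface over a finite field, with function field $K$. Let $\Xi\subset S$ be a strict normal crossings divisor. For a point $P$ of $S$ of codimension one or two, let $K_P$ be the fraction field of $\widehat\cO_{S,P}$. We call $P$ {\it special} if it is a generic point or a crossing point of $\Xi$.

\st{Lemma 6.1.1.}{Consider the $G$--torsors $E$ over $K$ which are unramified along all curves not contained in $\Xi$.

{\rm (i)} If $P$ is not special, then $E$ is trivial over $K_P$.

{\rm (ii)} If $P$ is special, then these torsors fall into finitely many classes over $K_P$.}

\pf By the above, $E$ extends in codimension one to the stack of $m$--th roots of the components of $\Xi$. It then extends to the whole stack, by purity in dimension two [CS 79]. Over a complete local ring, the extension is determined by its restriction to the residual gerbe, since the stack is tame and $G$ is smooth.

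Let $P$ be a closed point which is not a crossing point. The restriction to the residual gerbe is given by a homomorphism from $\mu_m$ to a split maximal torus and by a torsor under its centralizer. The centralizer is connected, since $G$ is simply connected. So this torsor is trivial by Lang's theorem. Hence $E$ comes from the split torus near $P$, and it is trivial over $K_P$. If $P$ is the generic point of a curve not in $\Xi$, we apply Harder's theorem. This proves (i).

At a crossing point there are finitely many torsors on the residual gerbe, because there are finitely many classes of homomorphisms $\mu_m^2\to G$ and the residue field is finite. At a generic point of $\Xi$, the torsor comes from an $M$--torsor over a global field, for one of finitely many $M$. By the previous paragraph, this $M$--torsor comes from a split torus at every place which is not a crossing point, so it is trivial there. By [Ha 75] it is determined by its class in $H^2$ of the fundamental group of $M$. This class is a tuple of Brauer classes of bounded exponent and bounded ramification, and (ii) follows.

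\sub{6.2. Two--dimensional local fields}

\st{Lemma 6.2.1.}{Let $\kappa$ be a local field, and let $G'$ be a strongly inner form of $G$ over $K=\kappa((t))$. Then $N(G')=G'(K)$.}

\pf By Lemma 1.3.1., the quotient $\Pi=G'(K)/N(G')$ has exponent dividing $30$. So unipotent elements, pro--unipotent groups and pro--$p$ groups have trivial image in $\Pi$. The group $G'(K)$ is generated by its parahoric subgroups. It therefore suffices to show that $M'(\kappa)$ has trivial image, for $M'$ as in 6.1.

We may replace $M'$ by a minimal Levi subgroup, and then by a $z$--extension with split kernel. Now its derived group is a product of groups ${\rm SL}_1(D_i)$, with $D_i$ central division algebras over $\kappa$ of degree $\le9$, and its abelianization $M^{ab}$ is a split torus. The group ${\rm SL}_1(D_i)(\kappa)$ is generated by a pro--$p$ group and the norm one torus of an unramified extension. So its image is trivial, by Hilbert's Theorem 90.

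Let $d$ be the least common multiple of the degrees of the $D_i$. Let $\kappa'$ be either the unramified extension of degree $d$, or the extension generated by a $d$--th root of a uniformizer. It contains a maximal subfield of each $D_i$. The cocharacters of the corresponding maximal torus of $M'$ which are defined over $\kappa'$ map onto the cocharacters of $M^{ab}$. So the image of $N(M')$ in $M^{ab}(\kappa)$ contains the norms from $\kappa'$. The norms from the two fields $\kappa'$ generate $M^{ab}(\kappa)$, and the lemma follows.

\sub{6.3. Patching}

\st{Proposition 6.3.1.}{Let $S\to B$ be a fibration of a smooth projective surface over a curve over a finite field, with smooth geometrically connected generic fibre $X/F$. Let $v$ be a place of $F$. If two $G$--torsors over $K=F(X)$ are isomorphic over $K_P$ for all points $P$ of the fibre at $v$, then they are isomorphic over $F_v(X)$.}

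\pf Let $G'$ be the automorphism group of the first torsor, and let $Y$ be the torsor of isomorphisms. By [HHK 15], \S 5, there is a finite set ${\cal P}$ of closed points of the fibre such that $Y$ has points over the patching fields $F_P$ and $F_U$. Here $P\in{\cal P}$, and $U$ runs over the components of the complement of ${\cal P}$. By [HHK 15], \S 3, it suffices to show that
$$\prod_\wp G'(F_\wp)=\prod_PG'(F_P)\cdot\prod_UG'(F_U),$$
where $\wp$ runs over the branches at the points of ${\cal P}$. The right hand side contains a neighbourhood of $1$ ([GP 23], Proposition 3.7, in the setting of \S 4 there). So it is enough to show that $G'(F_P)$ is dense in the product of the $G'(F_\wp)$ over the branches at $P$.

Given maximal tori over these fields $F_\wp$, we find a maximal torus $T$ over $F_P$ which is conjugate to each of them by an element close to $1$; it suffices to approximate regular elements of the Lie algebra. The $R$--trivial elements of $T(F_\wp)$ come from the quasi--trivial torus in a flasque resolution of $T$ [CS 77], and this torus has weak approximation. Hence the closure of $G'(F_P)$ contains $\prod_\wp N(G'_{F_\wp})$. We conclude by Lemma 6.2.1.

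\sect{\S 7. Hasse principle and applications}

\sub{7.1. Hasse principle}

\st{Theorem 7.1.1.}{Let $F$ be a global function field, and let $X$ be a smooth projective geometrically connected $F$--curve. Let $E,E'$ be $G$--torsors on $X$ which are isomorphic over $F_v(X)$ for all places $v$. Then they are isomorphic over a constant extension of $F(X)$ of $p$--power degree. If $G$ is not of type $E_8$, then they are isomorphic over $F(X)$.}

\pf The second assertion follows from the first one and Theorem 5.2.1. To prove the first one, replace the field of constants by its ${\bf Z}_p$--extension. We are then in the situation of \S 4.

By [JHS 11], the torsors $E$ and $E'$ are trivial over some $F_n(X)$. By Corollary 2.3.2. (ii), they are also trivial over $\widetilde F(X)$ for a regular extension $\widetilde F$. Choose $e$ large enough for Proposition 2.3.1. over $F_n$ and over $\widetilde F$, and for Corollaries 2.3.2. and 3.3.2. Let ${\cal C}$ be the class of geometrically integral components of the schemes $Z^e_\cL$. Its members are spanned, by Corollary 3.3.2.

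Call an \'etale divisor on $X$ {\it split} if its residue fields contain $F_n$. There are split divisors of arbitrarily large degree avoiding any finite set. The torsor $E$ is trivial along them, so the flags along them form a rational variety.

Let $Z\in{\cal C}$, with generic point $\eta$. Let $\Lambda$ be a sum of $N$ disjoint split divisors of large degree, avoiding $A_0$ and the finite sets of Proposition 2.3.1. Over $F_n$ it is the disjoint union of the $n$ conjugates of a divisor $\Lambda'$. Proposition 2.3.1., applied to $\Lambda'$, provides flags along $\Lambda'$ defined over $F_n(\eta)$. Together with their conjugates, they are flags along $\Lambda$ defined over $F(\eta)$. Adding these trivial poles gives a rational map $j:Z\rto Z'$. The component $Z'$ is smooth and receives a geometrically integral variety, so $Z'\in{\cal C}$. We check the conditions of Theorem 4.1.2.

\smallskip
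(a) Over $F_n$, the map $j$ factors through the product of $V$ and the variety of flags along $\Lambda-\Lambda'$. This product is covered by open subsets of affine spaces.

(b) All choices of flags along $\Lambda$ give $R$--equivalent points of $Z'$. Over $\widetilde F(Z)$, one of these choices factors through an open subset of an affine space over $\widetilde F$, by Proposition 2.3.1.

(c) The point $j(\eta)$ is $R$--equivalent to the point $z$ with generic flags along $\Lambda$. By Corollary 3.3.2., the end point map on the smooth scheme of sufficiently long chains of lines starting at $z$ is smooth at a suitable constant chain. So it is dominant.

\smallskip
It remains to find a member of ${\cal C}$ with points in all completions. By Lemma 2.2.1. over $F_s$ and Corollary 2.3.2. (i), there is some $Z\in{\cal C}$, say in $Z^e_\cL$. It has $F_v$--points for all $v$ outside a finite set $\Sigma$. Let $\Lambda_1$ be a split divisor of large degree. Then $Z^e_{\cL(\Lambda_1)}$ has $F_v$--points for all $v$. For $v\notin\Sigma$ we add trivial poles, and for $v\in\Sigma$ we apply Lemma 2.2.1. and 1.1. Adding trivial poles along a second split divisor brings general such points into a single member of ${\cal C}$, by Corollary 2.3.2. (i).

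By Theorem 4.1.2., some $Z_\cL$ has an $F$--point. Hence $E$ and $E'$ are generically isomorphic.

\medskip
We now come to the main result.

\st{Theorem 7.1.2.}{Let $K$ be the function field of a surface over a finite field of characteristic $p>7$. Let $E,E'$ be $G$--torsors over $K$ which are isomorphic over the completions at all divisorial valuations of $K$. Then they are isomorphic over a constant extension of $p$--power degree. If $G$ is not of type $E_8$, then they are isomorphic over $K$.

The same conclusion holds if $E$ and $E'$ are unramified outside a strict normal crossings divisor $\Xi$ on a smooth projective model $S$, and isomorphic over $K_P$ for all special points $P$.}

\pf Under the first hypothesis, choose $S$ and $\Xi$ by resolution of singularities. At a crossing point $P$, the proof of Lemma 6.1.1. shows that $E$ and $E'$ are loop torsors. This means that they are given by cocycles of the tame fundamental group of ${\rm Spec}\,\widehat\cO_{S,P}-\Xi$ with values in $G(\overline{\bf F}_p)$. By the main theorem of [G 24], two loop torsors are isomorphic as soon as they are isomorphic over the completion at the valuation given by blowing up $P$. So the second hypothesis holds.

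Assume the second hypothesis. By Lemma 6.1.1. (i), the torsors are isomorphic over $K_P$ for all $P$. By Theorem 5.2.1., we are free to make a constant extension of $p$--power degree. So Bertini's theorem gives a reduced very ample divisor $\Xi_0\supset\Xi$, and a smooth connected divisor $\Xi_\infty\in|\Xi_0|$ which meets $\Xi_0$ transversally at smooth points.

Blow up the base points of the pencil that they span. We obtain a fibration over $\bP^1$ with smooth geometrically connected generic fibre $X$, in which $\Xi$ is vertical. The base points are not special, so $E$ and $E'$ are trivial along the exceptional curves. Hence they extend to torsors on $X$. The result follows from Proposition 6.3.1. and Theorem 7.1.1.

\medskip
Both torsors are split by an extension of degree prime to $p$. So in type $E_8$ the variety ${\rm Isom}(E,E')$ has at least a zero--cycle of degree one.

\sub{7.2. Good reduction and maximal tori}

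Let $K$ be as in Theorem 7.1.2. Set $K^\sharp=K$ if $G$ is not of type $E_8$. In type $E_8$, let $K^\sharp$ be the constant ${\bf Z}_p$--extension of $K$. Let $V$ be a divisorial set of places of $K$, that is, the set of valuations given by the prime divisors of a normal model.

\st{Theorem 7.2.1.}{The following objects fall into finitely many isomorphism classes over $K^\sharp$.

{\rm (i)} The $G$--torsors over $K$ which are unramified at all $v\in V$.

{\rm (ii)} The elements of a fibre of $H^1(K,G)\to\prod_{v\in V}H^1(K_v,G)$.

{\rm (iii)} The strongly inner forms of $G$ with good reduction at all $v\in V$.

{\rm (iv)} The strongly inner forms of $G$ with the same isomorphism classes of maximal tori as a given one.}

\pf We may shrink $V$. So assume that it comes from $U=S-\Xi$, with $S$ and $\Xi$ as in 6.1. and $\Pic(U)=0$. Then (i) follows from Lemma 6.1.1. (ii) and Theorem 7.1.2. All the elements of a fibre are unramified outside the same finite subset of $V$, so (ii) follows from (i).

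A group as in (iii) is the twist of $G$ by a torsor on $U$ under the adjoint group. The obstruction to lifting it to $G$ lies in $H^2(U,\mu_n)$, where $\mu_n$ is the center of $G$. This group injects into ${\rm Br}(K)$, where the obstruction vanishes. Hence (iii) follows from (i). By [CRR 24], Theorem 1.1, the groups in (iv) have good reduction wherever the given one has. So (iv) follows from (iii).

\medskip
All the forms of type $F_4$ or $E_8$ are strongly inner. We obtain the following.

\st{Corollary 7.2.2.}{Over the function field of a surface over a finite field of characteristic $p>7$, only finitely many groups of type $F_4$ have good reduction at a given divisorial set of places, and only finitely many have the same maximal tori as a given one. The same holds in type $E_8$, up to isomorphism over the constant ${\bf Z}_p$--extension.}

\bigskip\bigskip
{\bf Bibliography}

\parindent=0pt \parskip=6pt

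[BLP 14] E. Bayer--Fluckiger, T-Y. Lee and R. Parimala, Embeddings of maximal tori in classical groups and explicit Brauer--Manin obstruction, preprint (2014).

[BS 68] A. Borel and T. A. Springer, Rationality properties of linear algebraic groups II, {\it T\^ohoku Math. J.} {\bf 20} (1968).

[BLR 90] S. Bosch, W. L\"utkebohmert and M. Raynaud, {\it N\'eron models}, Springer, 1990.

[BT 87] F. Bruhat and J. Tits, Groupes alg\'ebriques sur un corps local III, {\it J. Fac. Sci. Univ. Tokyo} {\bf 34} (1987).

[CRR 19] V. Chernousov, A. Rapinchuk and I. Rapinchuk, Spinor groups with good reduction, {\it Compos. Math.} {\bf 155} (2019).

[CRR 24] V. Chernousov, A. Rapinchuk and I. Rapinchuk, Simple algebraic groups with the same maximal tori, weakly commensurable Zariski--dense subgroups, and good reduction, {\it Adv. Math.} {\bf 438} (2024).

[CS 77] J-L. Colliot--Th\'el\`ene and J-J. Sansuc, La $R$--\'equivalence sur les tores, {\it Ann. Sci. \'Ec. Norm. Sup.} {\bf 10} (1977).

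[CS 79] J-L. Colliot--Th\'el\`ene and J-J. Sansuc, Fibr\'es quadratiques et composantes connexes r\'eelles, {\it Math. Ann.} {\bf 244} (1979).

[G 24] P. Gille, Loop torsors and Abhyankar's lemma, arXiv:2406.16435.

[GP 23] P. Gille and R. Parimala, A local--global principle for twisted flag varieties, arXiv:2301.07572.

[GHS 03] T. Graber, J. Harris and J. Starr, Families of rationally connected varieties, {\it J. Amer. Math. Soc.} {\bf 16} (2003).

[H 58] M. Hall, Solution of the Burnside problem for exponent six, {\it Illinois J. Math.} {\bf 2} (1958).

[Hr 94] D. Harari, M\'ethode des fibrations et obstruction de Manin, {\it Duke Math. J.} {\bf 75} (1994).

[HHK 15] D. Harbater, J. Hartmann and D. Krashen, Local--global principles for torsors over arithmetic curves, {\it Amer. J. Math.} {\bf 137} (2015).

[Ha 75] G. Harder, \"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III, {\it J. reine angew. Math.} {\bf 274/275} (1975).

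[JHS 11] A. J. de Jong, X. He and J. Starr, Families of rationally simply connected varieties over surfaces and torsors for semisimple groups, {\it Publ. Math. IH\'ES} {\bf 114} (2011).

[Ko 96] J. Koll\'ar, {\it Rational curves on algebraic varieties}, Springer, 1996.

[Ko 00] J. Koll\'ar, Fundamental groups of rationally connected varieties, {\it Michigan Math. J.} {\bf 48} (2000).

[KT 25] J. Koll\'ar and Z. Tian, Stable maps of curves and algebraic equivalence of 1--cycles, {\it Duke Math. J.} {\bf 174} (2025).

[NP 01] B. C. Ng\^o and P. Polo, R\'esolutions de Demazure affines et formule de Casselman--Shalika g\'eom\'etrique, {\it J. Algebraic Geom.} {\bf 10} (2001).

[PP 03] R. Parimala and R. Preeti, Hasse principle for classical groups over function fields of curves over number fields, {\it J. Number Theory} {\bf 101} (2003).

[PR 10] G. Prasad and A. Rapinchuk, Local--global principles for embedding of fields with involution into simple algebras with involution, {\it Comment. Math. Helv.} {\bf 85} (2010).

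[RaR 84] M. S. Raghunathan and A. Ramanathan, Principal bundles on the affine line, {\it Proc. Indian Acad. Sci.} {\bf 93} (1984).

[RR 20] A. Rapinchuk and I. Rapinchuk, Linear algebraic groups with good reduction, {\it Res. Math. Sci.} {\bf 7} (2020).

[R 26] I. Rapinchuk, Simple algebraic groups with good reduction, the genus problem, and unramified cohomology, arXiv:2611.11631.

[St 65] R. Steinberg, Regular elements of semisimple algebraic groups, {\it Publ. Math. IH\'ES} {\bf 25} (1965).

[TX 26] Z. Tian and Z. Xu, Integral Tate conjecture for one--cycles and local--global principle for rationally connected varieties, arXiv:2612.03876.

\end{document}
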